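\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Con}{{\rm Con}^\omega}
\newcommand{\dist}{{\rm dist}}
\newcommand{\BS}{{\rm BS}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[The maximal number of asymptotic cones]{A finitely presented group with the maximal number of asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a finitely presented group with continuum many asymptotic cones whose fundamental groups are pairwise non-isomorphic. This solves a problem posed by Sapir. The number is optimal under the Continuum Hypothesis. If the Continuum Hypothesis fails, the same group has $2^{2^{\aleph_0}}$ such cones, which is again optimal.
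\end{abstract}

\maketitle

\section{Introduction}

An asymptotic cone of a metric space is a limit of rescaled copies of that space. The idea comes from Gromov's work on polynomial growth \cite{Gro81}, and the general definition is due to van den Dries and Wilkie \cite{DW}. For a finitely generated group $G$ the limit involves two parameters, a non-principal ultrafilter $\omega$ and a scaling sequence $d=(d_n)$. It is denoted by $\Con(G,d)$.

Gromov \cite{Gro93} asked how many different cones one group can have. Thomas and Velickovic \cite{TV} found a group with two non-homeomorphic cones, and Dru\c tu and Sapir \cite{DS} found one whose cones have continuum many fundamental groups. These groups are infinitely presented. Kramer, Shelah, Tent and Thomas \cite{KSTT} showed that the answer depends on the Continuum Hypothesis (CH). Under CH a finitely generated group has at most $2^{\aleph_0}$ cones up to isometry. A uniform lattice in $SL_3(\RR)$ has $2^{2^{\aleph_0}}$ cones up to homeomorphism if CH fails, but only one if CH holds.

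Less is known about finitely presented groups when no set-theoretic assumption is made. Olshanskii and Sapir \cite{OS} obtained two cones with different fundamental groups. Osin and Ould Houcine \cite{OOH} obtained a countably infinite family of pairwise non-homeomorphic cones. Sapir \cite[Problem 2.1]{Sap} asked whether a finitely presented group can have continuum many cones under CH, and suggested trying to distinguish them by their fundamental groups. We solve the problem in this stronger form.

\begin{thm}\label{main}
There is a finitely presented group $\Gamma$ with the following properties.
\begin{enumerate}
\item[(a)] For each non-principal ultrafilter $\omega$ there are $2^{\aleph_0}$ scaling sequences $d$ for which the groups $\pi_1(\Con(\Gamma,d))$ are pairwise non-isomorphic.
\item[(b)] If CH fails, then $\Gamma$ has $2^{2^{\aleph_0}}$ asymptotic cones with pairwise non-isomorphic fundamental groups.
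\end{enumerate}
\end{thm}

There are only $2^{2^{\aleph_0}}$ pairs $(\omega,d)$. Together with the bound from \cite{KSTT} (see Remark \ref{rem-bound}), this shows that the count cannot be improved.

\begin{cor}
Whether or not CH holds, no finitely generated group has more asymptotic cones up to isometry than $\Gamma$ has up to homotopy equivalence.
\end{cor}

The cones in \cite{OOH} are distinguished by their connectivity degree, the least size of a finite separating set, which is shown to take the value $1$ and all prime values. An invariant with more values is needed here. By a \emph{cut} in a connected space $X$ we mean a closed, at most countable subset with disconnected complement. Let $\mathcal A(X)$ be the group of those homeomorphisms of $X$ which map every minimal (with respect to inclusion) cut onto itself. Its isomorphism type is a topological invariant of $X$.

\begin{thm}\label{thm-A}
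There is a finitely presented group $\Gamma_0$ with the following property. Let $A$ be a direct sum of at most countably many finite cyclic groups. Then there is a scaling sequence $d$ such that, for all non-principal $\omega$, we have $\mathcal A(\Con(\Gamma_0,d))\cong A$, and the least cardinality of a cut in $\Con(\Gamma_0,d)$ is $|A|$.
\end{thm}

In particular, every positive integer is the connectivity degree of a cone of $\Gamma_0$, so Theorem \ref{thm-A} contains the main theorem of \cite{OOH}. We pass from homeomorphism types to fundamental groups by means of a general rigidity result. Let $\BS=\langle a,t\mid tat^{-1}=a^2\rangle$.

\begin{thm}\label{thm-B}
Let $G$ be any finitely generated group. If two asymptotic cones of $G*\BS$ have isomorphic fundamental groups, then they are homeomorphic.
\end{thm}

The proof of Theorem \ref{thm-A} follows the plan of \cite{OOH}, which combines the central extensions of Olshanskii, Osin and Sapir \cite{OOS} with Ould Houcine's center-preserving Higman embedding \cite{Ould}. The quadratic distortion bound of \cite{OOH} suffices to isolate one cyclic summand of the center at a given scale. We need many summands at comparable scales, and hence linear bounds. We obtain them by building the central elements from words of high Kolmogorov complexity, so that \emph{no} finitely presented overgroup can shorten them by more than a constant factor.

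The model for Theorem \ref{thm-B} is a theorem of Eda \cite{Eda02}: one-dimensional, path connected, locally path connected metric spaces which are nowhere semilocally simply connected are determined by their fundamental groups. The idea of attaching small loops to a space in order to encode it in a fundamental group is due to Conner and Eda \cite{CE,Eda20}, and small essential loops in cones of $\BS$ were found by Burillo \cite{Bur}. Since nothing is known about the dimension or the fundamental groups of the cones of $G$, we prove a criterion which involves neither (Theorem \ref{thm-rigid}).

Section 2 computes $\mathcal A(X)$ for cones of certain central extensions. Section 3 constructs $\Gamma_0$ and proves Theorem \ref{thm-A}. Section 4, which does not use these two results, proves Theorem \ref{thm-B}. Theorem \ref{main} is deduced in Section 5.

\section{Countable cuts in asymptotic cones and central extensions}

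We write $|g|$ for the word length of an element of a finitely generated group $G$, and $g^h$ for $h^{-1}gh$. A \emph{scaling sequence} is an unbounded non-decreasing sequence $d=(d_n)$ of positive numbers. The cone $\Con(G,d)$ is the set of sequences $(g_n)$ with $|g_n|=O(d_n)$, with the pseudometric $\lim^\omega|g_n^{-1}h_n|/d_n$, after points at distance zero have been identified. The class of $(g_n)$ is denoted by $(g_n)^\omega$. The cone is a homogeneous geodesic space of cardinality at most $2^{\aleph_0}$. In particular, components of its open subsets are open and path connected.

Let $Z$ be a central subgroup of $G$. The points $(z_n)^\omega$ with $z_n\in Z$ form a subspace $\Con(Z,d)$ of $\Con(G,d)$. Under termwise multiplication it is an abelian group, which acts on $\Con(G,d)$ by isometries. By centrality,
\begin{equation}\label{displ}
\dist(x,\alpha x)=\dist(1,\alpha)\qquad\text{for all } \alpha\in\Con(Z,d),\ x\in\Con(G,d).
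\end{equation}

Cut points will be supplied by the following result.

\begin{lem}[Osin, Ould Houcine {\cite[Lemma 2.2(b)]{OOH}}]\label{lem-OOH}
Let $S$ be a subgroup of a finitely generated group $R$, and assume that $S^r\cap S=\{1\}$ for some $r\in R$. Then all asymptotic cones of $\langle R,q\mid s^q=s,\ s\in S\rangle$ have cut points.
\end{lem}

The next proposition is an analogue of \cite[Theorem 5.8]{OOS} which allows $\Con(Z,d)$ to be infinite.

\begin{prop}\label{prop-cuts}
Let $Z\le G\le L$, where $L$ is finitely generated, $Z$ is central in $L$, and $G^c\cap G=Z$ for some $c\in L$. Put
$$\Gamma_0=\langle L,q\mid g^q=g,\ g\in G\rangle,\qquad X=\Con(\Gamma_0,d).$$
Suppose that $A=\Con(Z,d)\subseteq X$ is discrete and at most countable. Then every $A$-orbit in $X$ is a cut, and every cut contains an $A$-orbit. Moreover, $\mathcal A(X)\cong A$.
\end{prop}

\begin{proof}
We generate $\Gamma_0$ by $q$ and a finite generating set of $L$. Note that $Z$ is central in $\Gamma_0$. Let $Y=\Con(\Gamma_0/Z,d)$ and let $p\colon X\to Y$ be the natural $1$-Lipschitz map. Lifting geodesic words, we see that $p$ maps each open ball onto an open ball of the same radius. Thus $p$ is open and surjective. If $(g_n)^\omega$ and $(h_n)^\omega$ have the same image, then $h_n=z_ng_ne_n$ with $z_n\in Z$, $|z_n|=O(d_n)$ and $\lim^\omega|e_n|/d_n=0$. Hence the fibers of $p$ are the $A$-orbits.

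By Lemma \ref{lem-OOH}, applied to $G/Z\le L/Z$, and by homogeneity, every $y\in Y$ is a cut point. Since $X\setminus p^{-1}(y)$ maps onto $Y\setminus\{y\}$, every orbit is a cut.

Now let $C\subset X$ be closed and at most countable. We claim that any two points $x,\alpha x\notin C$, where $\alpha\in A$, lie in the same component of $X\setminus C$. Write $x=(g_n)^\omega$ and $\alpha=(z_n)^\omega$. Let $\chi\colon\Gamma_0\to\ZZ$ be the exponent sum of $q$, and define $\eta\colon X\to\RR$ by $\eta((h_n)^\omega)=\lim^\omega\chi(h_n)/d_n$. Choose $\e>0$ so that the $\e$-balls about $x$ and $\alpha x$ miss $C$. Then choose $\tau\in(0,\e)$ with $\eta(x)+\tau\notin\eta(C)$, and put
$$x'=(g_nq^{\lfloor\tau d_n\rfloor})^\omega .$$
The points $x'$ and $\alpha x'$ lie in the $\e$-balls about $x$ and $\alpha x$, respectively. As $\Gamma_0$ retracts onto $L$ by killing $q$, each $z_n$ is represented by a geodesic word without $q^{\pm1}$. The paths which start at $g_nq^{\lfloor\tau d_n\rfloor}$ and are labelled by these words have length $O(d_n)$. Their limit is a path from $x'$ to $\alpha x'$ on which $\eta$ has the constant value $\eta(x)+\tau$. This path misses $C$, and the claim follows.

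By the claim, the components of $X\setminus C$ have pairwise disjoint open images in $Y$. If $C$ contains no orbit, these images cover $Y$. Since $Y$ is connected, $C$ is then not a cut.

Thus the minimal cuts are exactly the orbits. By (\ref{displ}), $A$ acts freely, so $A\le\mathcal A(X)$. Conversely, any $\psi\in\mathcal A(X)$ has the form $\psi(x)=\alpha(x)x$ with $\alpha(x)\in A$. By (\ref{displ}) again,
$$\dist(\alpha(x),\alpha(x'))=\dist(\alpha(x)x,\alpha(x')x)\le\dist(\psi(x),\psi(x'))+\dist(x,x').$$
So $x\mapsto\alpha(x)$ is a continuous map from a connected space to a discrete one. It is therefore constant, and $\psi\in A$.
\end{proof}

\section{Incompressible central subgroups and Higman embeddings}

We first construct a central subgroup whose metric can be estimated in all finitely presented overgroups at once.

\begin{prop}\label{prop-G}
Let $(m_k)_{k\ge1}$ be a recursive sequence of positive integers. There exist a finitely generated recursively presented group $G$ and a central subgroup $Z\le G$ with the following properties.
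\begin{enumerate}
\item[(a)] $Z$ is generated by a recursively enumerable set of words, and $Z=\bigoplus_{k\ge1}\langle z_k\rangle$, where $z_k$ has order $m_k$.
\item[(b)] For every finitely presented group containing $G$ there is $C>0$ such that the word length in that group satisfies the following. If $z=\prod_i z_i^{j_i}\in Z$, where $0\le j_i<m_i$, and if $j_k\ne0$, then
$$2^k/C\le|z|\le C\sum_i j_i2^i .$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\{a,b\}^*$ be the set of positive words in $a,b$, and let $\|v\|$ denote the length of a word $v$. Let $\mathcal W_k$ be the set of positive words of length $2^k$, ordered lexicographically. Fix a standard enumeration $\varphi_0,\varphi_1,\dots$ of the partial recursive functions $\NN\times\{a,b\}^*\to\{a,b\}^*$. Call $w\in\mathcal W_k$ \emph{compressible} if
$$w=\varphi_e(k,v)\quad\text{for some $e$ and $v$ with } e+1+\|v\|<2^k .$$
The compressible words form a recursively enumerable set. We use the usual counting argument from the theory of Kolmogorov complexity \cite{LV}: the pairs $(e,v)$ above are coded by distinct words $a^ebv$ of length less than $2^k$, so there are fewer than $|\mathcal W_k|$ of them. Hence $\mathcal W_k$ has a least incompressible word $w_k$.

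Put $E=\bigcup_k\{w\in\mathcal W_k: w\le w_k\}$. A word of $\mathcal W_k$ lies in $E$ exactly when all its predecessors are compressible, so $E$ is recursively enumerable. Let $r_w=[x,wyw^{-1}]$. Define $G$ by the generators $a,b,x,y$ and the following relations, for all $k$ and all $w\in E\cap\mathcal W_k$:
\begin{itemize}
\item $r_w$ commutes with $a,b,x,y$, and $r_w^{m_k}=1$;
\item $r_w=1$, if $w$ is compressible.
\end{itemize}
These relations are recursively enumerable. Let $Z=\langle r_w: w\in E\rangle$ and $z_k=r_{w_k}$. Then $Z$ is central and is generated by the $z_k$, since all other $r_w$ with $w\in E$ are trivial.

To finish the proof of (a), we map $G$ to a variant of Hall's groups \cite{Hall}. Let $F=F(a,b)$, and let $D=\bigoplus_k\ZZ/m_k\ZZ$ with standard generators $\delta_k$. Define a biadditive map $\beta\colon\ZZ F\times\ZZ F\to D$ on $g,h\in F$ by $\beta(g,h)=\delta_k$ if $g^{-1}h=w_k$, and $\beta(g,h)=0$ if $g^{-1}h$ is none of the $w_k$. Let $M$ be the group $\ZZ F\times\ZZ F\times D$ with multiplication
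$$(\xi,\nu,\delta)(\xi',\nu',\delta')=(\xi+\xi',\ \nu+\nu',\ \delta+\delta'+\beta(\xi,\nu')).$$
The group $F$ acts on $M$ by left multiplication on the first two coordinates, and $D$ is central in $M\rtimes F$. Send $a,b$ to themselves, $x$ to $(1,0,0)$ and $y$ to $(0,1,0)$. Then $r_w$ goes to $\beta(1,w)\in D$. So we obtain a homomorphism $G\to M\rtimes F$ with $z_k\mapsto\delta_k$, which proves (a).

Now let $R\ge G$ be finitely presented. The word $r_{w_k}$ has length $4\cdot2^k+4$, which gives the upper bound in (b). For the lower bound, code the generators of $R$ and their inverses by distinct positive words of a common length $\ell$. Consider the following algorithm with input $(k,v)$. It decodes $v$ as a word $V$ in the generators of $R$, and searches for an equality
$$V=r_{v_1}\cdots r_{v_s},\qquad v_1,\dots,v_s\in E,$$
which holds in $R$. Such equalities can be enumerated. When the first one is found, the algorithm outputs the largest of the words $v_i$ that lie in $\mathcal W_k$, if there are any. This algorithm computes some $\varphi_e$, where $e$ depends neither on $k$ nor on $z$.

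Let $v$ be the code of a geodesic word for $z$, and suppose $j_k\neq0$. The search succeeds, because $z\in Z$. Among the elements $r_w$ with $w\in E$, only $r_{w_k}$ has a nontrivial component in $\langle z_k\rangle$. So $w_k$ is one of the $v_i$. Since it is the largest word in $E\cap\mathcal W_k$, we get $\varphi_e(k,v)=w_k$. As $w_k$ is incompressible,
$$2^k\le e+1+\ell|z|\le(e+1+\ell)|z|.\qedhere$$
\end{proof}

We also need a Higman embedding which keeps $Z$ central. Such embeddings are due to Ould Houcine \cite{Ould}; see also \cite[Section 3]{OOH}. We give a short proof of the version required here. The letter $s$ plays the same role as in those papers, while the letter $u$ replaces their small cancellation argument.

\begin{lem}\label{lem-embed}
Let $G$ be a finitely generated recursively presented group, and let $Z$ be a central subgroup generated by a recursively enumerable set of words. Then $G$ embeds in a finitely presented group $L$ so that $Z$ is central in $L$ and $G^c\cap G=Z$ for some $c\in L$.
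\end{lem}

\begin{proof}
The group $G_1=\langle G,c\mid z^c=z,\ z\in Z\rangle$ is recursively presented, and $Z$ is central in it. By Britton's lemma, $G^c\cap G=Z$. Higman's theorem \cite{Hig} gives an embedding $\iota$ of $G_1$ in a finitely presented group $P$. Identify $G_1$ with the second factor of $P\times G_1$, and form the HNN-extension
$$K=\langle P\times G_1,\,s\mid (\iota(g),z)^s=(\iota(g),gz),\ g\in G_1,\ z\in Z\rangle .$$
Here $s$ centralizes $Z$, and $G$ meets each of the two associated subgroups exactly in $Z$. By Britton's lemma, the homomorphism $G_1\to K$ which is the identity on $G$ and sends $c$ to $s$ is injective. Hence
$$L=\langle K,u\mid c^u=s,\ \ g^u=g,\ g\in G\rangle$$
is an HNN-extension of $K$. It contains $G_1$, and $Z$ is central in it.

To see that $L$ is finitely presented, keep only the following relations:
\begin{itemize}
\item the defining relations of $P$;
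\item the generators of $P$ commute with the generators of $G_1$;
\item $\iota(g)^s=\iota(g)g$ for each generator $g$ of $G_1$;
\item $c^u=s$, and $g^u=g$ for each generator $g$ of $G$.
\end{itemize}
They imply $\iota(W)^s=\iota(W)W$ for every word $W$ in the generators of $G_1$. If $W$ is a relator of $G_1$, then $\iota(W)=1$ follows from the relations of $P$, and so $W=1$ follows as well. In particular $c$ commutes with $Z$. So does $u$, and hence so does $s=c^u$. This recovers all relations of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Let $T_1,T_2,\dots$ be a recursive list of the nonempty finite tuples of positive integers, in which each tuple occurs infinitely often. We write down a recursive sequence $(m_k)$ in steps. At step $j$, append terms equal to $1$ until the total number $k_j$ of terms satisfies
\begin{equation}\label{gap}
\sum_{i\le k_j}(m_i-1)2^i\le 2^{k_j}/j,
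\end{equation}
and then append $T_j$. This is possible because terms equal to $1$ do not change the left side of (\ref{gap}).

Take $Z\le G$ from Proposition \ref{prop-G}, then $L$ from Lemma \ref{lem-embed}, and define $\Gamma_0$ as in Proposition \ref{prop-cuts}. Since $G$ is finitely generated, $\Gamma_0$ is finitely presented. Let $C$ be the constant given by Proposition \ref{prop-G}(b) for $\Gamma_0$.

Write $A=\bigoplus_{i\ge1}\ZZ/a_i\ZZ$ with $a_i\ge1$. Choose $j(1)<j(2)<\cdots$ with $T_{j(n)}=(a_1,\dots,a_n)$. Put $\kappa_n=k_{j(n)}$ and $d_n=2^{\kappa_n}$. By Proposition \ref{prop-cuts}, it suffices to show that $\Con(Z,d)$ is discrete and isomorphic to $A$.

For $\alpha=(\alpha_i)\in A$, where $0\le\alpha_i<a_i$, let
$$\zeta_n(\alpha)=\prod_{i\le n}z_{\kappa_n+i}^{\alpha_i}.$$
Each $\zeta_n\colon A\to Z$ is a homomorphism, and $|\zeta_n(\alpha)|\le Cd_n\sum_i\alpha_i2^i$. If $\alpha\ne0$, then $|\zeta_n(\alpha)|\ge d_n/C$ for all large $n$. Hence $\alpha\mapsto(\zeta_n(\alpha))^\omega$ is an injective homomorphism $A\to\Con(Z,d)$ with discrete image.

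To prove surjectivity, let $g_n\in Z$ and $|g_n|\le Md_n$. Choose $I\ge1$ with $2^I\ge CM$. By the lower bound in Proposition \ref{prop-G}(b), $g_n$ involves no $z_k$ with $k>\kappa_n+I$. So for $n\ge I$ we have $g_n=g_n'\zeta_n(\alpha^{(n)})$, where $g_n'\in\langle z_k:k\le\kappa_n\rangle$ and $\alpha^{(n)}$ belongs to the finite group $\bigoplus_{i\le I}\ZZ/a_i\ZZ$. By (\ref{gap}), $|g_n'|\le Cd_n/n$. The element $\alpha^{(n)}$ takes a single value $\alpha$ for $\omega$-almost all $n$. Therefore $(g_n)^\omega=(\zeta_n(\alpha))^\omega$.
\end{proof}

\section{Fundamental groups of asymptotic cones and free products}

In this section a \emph{ball} is an open ball $B(x,r)$, $r>0$, in a geodesic space $X$. A \emph{detector} in a ball $V$ is a continuous map $f\colon X\to\RR/\ZZ$ which vanishes outside a closed subset of $X$ contained in $V$, and which has nonzero degree on some loop in $V$. Theorem \ref{thm-B} will follow from the next result and Lemma \ref{lem-detect}.

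\begin{thm}\label{thm-rigid}
Let $X$ and $X'$ be geodesic spaces in which every ball has a detector. If $\pi_1(X)\cong\pi_1(X')$, then $X$ and $X'$ are homeomorphic.
\end{thm}

We use the following special case of \cite[Theorem 1.3]{Eda11}; see \cite{BC} for related results. Let $\mathbb H$ be the Hawaiian earring, and let $\ell_n\in\pi_1(\mathbb H)$ be the class of its $n$-th circle.

\begin{thm}[Eda]\label{thm-Eda}
For any groups $H,K$, a homomorphism $\pi_1(\mathbb H)\to H*K$ maps all but finitely many $\ell_n$ into a single conjugate of $H$ or of $K$.
\end{thm}

Let $X$ be a geodesic space and $\pi=\pi_1(X)$. Each loop in $X$ determines a conjugacy class in $\pi$. For a ball $V$, let $N(V)$ be the normal subgroup generated by the classes of loops in $V$. For a homomorphism $h$ defined on $\pi$, put
$$W_X(h)=\{x\in X:\ h(N(B(x,r)))\ne\{1\}\text{ for all }r>0\}.$$
We call homomorphisms $h\colon\pi\to H$ and $k\colon\pi\to K$ \emph{independent} if they are the compositions of one homomorphism $\pi\to H*K$ with the two natural retractions. This notion is purely algebraic. The next lemma adapts Eda's arguments on free products \cite{Eda11}.

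\begin{lem}\label{lem-indep}
If $h$ and $k$ are independent, then the following hold.
\begin{enumerate}
\item[(a)] $W_X(h)\cap W_X(k)=\emptyset$.
\item[(b)] Every loop contained in $W_X(h)$ is killed by $k$.
\end{enumerate}
\end{lem}

\begin{proof}
By choosing a path from the base point to each point of $X$, extend $\pi\to H*K$ to a morphism $\Phi$ from the fundamental groupoid of $X$ to $H*K$. Let $P(x,r)\le H*K$ consist of the images of the loops in $B(x,r)$ based at $x$.

We claim that for each $x$ some $P(x,r_x)$ is conjugate into a factor. Suppose not. A subgroup of $H*K$ which is not conjugate into a factor contains an element which is not conjugate into a factor. Indeed, the product of two nontrivial elements fixing different vertices of the Bass--Serre tree is hyperbolic. Choose such an element in each $P(x,1/n)$. The corresponding loops define a continuous map $\mathbb H\to X$, contradicting Theorem \ref{thm-Eda}. This proves the claim. It follows that $h$ or $k$ kills $N(B(x,r_x))$, which gives (a).

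Recall that distinct conjugates of $H$ intersect trivially. If $x\in W_X(h)$, then every $P(x,r)$ has nontrivial image in $H$. So the groups $P(x,r)$, $r\le r_x$, lie in a unique conjugate $H_x$ of $H$. Let $\sigma$ be a path in $B(x,r_x)$ from $x$ to a point $y\in W_X(h)$. For small $r$ we have $\Phi(\sigma)P(y,r)\Phi(\sigma)^{-1}\le P(x,r_x)$, whence $\Phi(\sigma)H_y\Phi(\sigma)^{-1}=H_x$. Thus, for a loop $\gamma\colon[0,1]\to W_X(h)$, the subgroup
$$\Phi(\gamma|_{[0,\tau]})\,H_{\gamma(\tau)}\,\Phi(\gamma|_{[0,\tau]})^{-1}$$
is a locally constant, and hence constant, function of $\tau$. So $\Phi(\gamma)$ normalizes $H_{\gamma(0)}$. A nontrivial free factor is its own normalizer, so $\Phi(\gamma)\in H_{\gamma(0)}$. This gives (b).
\end{proof}

Independent pairs are produced as follows.

\begin{lem}\label{lem-split}
Let $V$ be a ball and let $S\subseteq V$ be closed in $X$. Let $f_i\colon X\to\RR/\ZZ$, $i\in I$, be continuous maps vanishing outside $S$. Define $k\colon\pi\to\RR^I$ by $k(\gamma)=(\deg f_i\circ\gamma)_{i\in I}$. If $h\colon\pi\to H$ kills $N(V)$, then $h$ and $k$ are independent.
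\end{lem}

\begin{proof}
We may take the center of $V$ as the base point. Using geodesics from this point, extend $h$ to a morphism $\tilde h$ on the fundamental groupoid of $X$. It is trivial on all paths in $V$. Extend $k$ to the morphism $\tilde k$ which assigns to a path $\sigma$ the increments of real lifts of the maps $f_i\circ\sigma$. It is trivial on all paths in $X\setminus S$.

The open sets $V$ and $X\setminus S$ cover $X$, and both morphisms are trivial on paths in their intersection. By the van Kampen theorem for groupoids \cite[Section 6.7]{Brown}, there is a morphism from the fundamental groupoid of $X$ to $H*\RR^I$ which equals $\tilde k$ on paths in $V$ and $\tilde h$ on paths in $X\setminus S$. Its compositions with the two retractions agree with $\tilde h$ and $\tilde k$ on both open sets, and hence everywhere. It remains to restrict this morphism to $\pi$.
\end{proof}

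\begin{proof}[Proof of Theorem \ref{thm-rigid}]
Identify both fundamental groups with one group $\pi$, so that $N(V)\le\pi$ is defined for balls of either space. A sequence of balls \emph{converges} to a point if each neighborhood of the point contains all but finitely many of them. Each step below also holds with $X$ and $X'$ interchanged.

\smallskip
\emph{Step 1. If $U,V$ are balls in $X$ and $N(U)\le N(V)$, then $U\cap V\ne\emptyset$.}

Otherwise the degree homomorphism of a detector in $U$ would kill $N(V)$ but not $N(U)$.

\smallskip
\emph{Step 2. Suppose that balls $V_n$ converge to $x\in X$. Then, along a subsequence, there are balls $V_n'$ converging to a point of $X'$ such that $N(V_n')\le N(V_n)$.}

Replace each $V_n$ by a smaller ball whose closure misses $x$. After passing to a subsequence, the $V_n$ are then pairwise disjoint. Let $f_n$ be a detector in $V_n$, with nonzero degree on a loop $\gamma_n$ in $V_n$. Let $\sigma_n$ be a geodesic from $x$ to the base point of $\gamma_n$. The loops $\sigma_n\gamma_n\sigma_n^{-1}$ shrink to $x$, so their infinite concatenation $\gamma$ is a continuous loop. The map $f_n$ vanishes on $\gamma_m$ for $m\ne n$, and by continuity it has degree zero on a sufficiently distant tail of the concatenation. Therefore $f_n$ has nonzero degree on $\gamma$, for every $n$.

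Let $\gamma'$ be a loop in $X'$ which represents the same conjugacy class of $\pi$ as $\gamma$. By Lemma \ref{lem-split}, the quotient map $h_n\colon\pi\to\pi/N(V_n)$ and the degree homomorphism of $f_n$ are independent. By Lemma \ref{lem-indep}(b), applied in $X'$, the loop $\gamma'$ contains a point $x'_n\notin W_{X'}(h_n)$. So some ball $V_n'$ about $x_n'$, of radius less than $1/n$, satisfies $N(V_n')\le N(V_n)$. Since $\gamma'$ is compact, a subsequence of these balls converges.

\smallskip
\emph{Step 3. A relation between $X$ and $X'$.}

Call balls $V\subseteq X$ and $V'\subseteq X'$ \emph{linked} if $N(U)\le N(V)\cap N(V')$ for some ball $U$ in one of the two spaces. Every ball contains a convergent sequence of balls, so by Step 2 we can take $U$ in whichever space we wish. By Step 1 we can then shrink $U$ so that it lies in $V$, or in $V'$, respectively.

Write $x\sim x'$ if every ball centered at $x\in X$ is linked with every ball centered at $x'\in X'$. In the situation of Step 2, the point $x$ is related to the limit of the balls $V_n'$. In particular, every point of $X$ is related to some point of $X'$.

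\smallskip
\emph{Step 4. If $x\sim x_1'$ and $x\sim x_2'$, then $x_1'=x_2'$.}

Suppose that $\dist(x_1',x_2')=4r>0$. For $i=1,2$ and each $n\ge1$, choose a ball $U_{i,n}\subseteq B(x_i',r)$ with $N(U_{i,n})\le N(B(x,1/n))$, and a detector $f_{i,n}$ in $U_{i,n}$. Let $k_i\colon\pi\to\RR^{\NN}$ record the degrees of $f_{i,1},f_{i,2},\dots$. The homomorphism $k_1$ kills $N(B(x_2',2r))$, and all $f_{2,n}$ vanish outside the closed $r$-ball about $x_2'$. By Lemma \ref{lem-split}, applied in $X'$, the homomorphisms $k_1$ and $k_2$ are independent. But neither of them kills any $N(B(x,1/n))$. So $x\in W_X(k_1)\cap W_X(k_2)$, contrary to Lemma \ref{lem-indep}(a).

\smallskip
By Steps 3 and 4 and symmetry, $\sim$ is the graph of a bijection $\psi\colon X\to X'$.

\smallskip
\emph{Step 5. The map $\psi$ is continuous.}

Let $x_n\to x$. It suffices to show that a subsequence of $(\psi(x_n))$ converges to $\psi(x)$. Choose balls $V_n\subseteq B(x_n,1/n)$ with $N(V_n)\le N(B(\psi(x_n),1/n))$. They converge to $x$. Along a subsequence, Step 2 gives convergent balls $V_n'$ with $N(V_n')\le N(V_n)$, and their limit is $\psi(x)$ by Step 3. By Step 1, $V_n'$ meets $B(\psi(x_n),1/n)$. Hence $\psi(x_n)\to\psi(x)$ along this subsequence.

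By symmetry $\psi^{-1}$ is continuous too.
\end{proof}

\begin{lem}\label{lem-detect}
For any finitely generated group $G$, every ball in $X=\Con(G*\BS,d)$ has a detector.
\end{lem}

\begin{proof}
Generate $G*\BS$ by $a$, $t$ and a finite generating set of $G$. Then $Y=\Con(\BS,d)$ is isometrically embedded in $X$. Let $o=(1)^\omega$ and $\e>0$. By homogeneity, it suffices to find a detector in $B(o,26\e)$. We first work in $Y$.

Write $\BS=\ZZ[1/2]\rtimes\ZZ$, where $(u,k)(v,l)=(u+2^kv,k+l)$, $a=(1,0)$ and $t=(0,1)$. For an integer $m\ge1$ we have
\begin{align}
|(v,l)|\le m\ &\Longrightarrow\ v\in2^{-m}\ZZ,\ \ |v|\le m2^m;\label{bs1}\\
v\in2^{-m}\ZZ,\ \ |v|\le2^m,\ \ |l|\le m\ &\Longrightarrow\ |(v,l)|\le8m.\label{bs2}
\end{align}
Indeed, in (\ref{bs1}) the number $v$ is a sum of at most $m$ terms $\pm2^j$ with $|j|\le m$. For (\ref{bs2}), move the second coordinate to $-m$, then up to $m$ while writing the binary digits of $v$, and then to $l$.

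Put $m_n=\lceil\e d_n\rceil$, and define a Lipschitz function $\eta\colon Y\to\RR$ by $\eta((u_n,k_n)^\omega)=\lim^\omega k_n/m_n$. Let $O$ be the component of $o$ in $\{y\in Y:|\eta(y)|<1\}$. It is open in $Y$, and $|\eta|=1$ on its boundary. Define $\lambda\colon Y\to[0,1)$ to be $(\eta+1)/2$ on $O$ and $0$ elsewhere. Then $\lambda$ is continuous modulo $1$.

Let $(u_n,k_n)^\omega\in O$. Join $o$ to this point by a finite chain of points of $O$ with $J$ steps, each shorter than $\e$, and choose representatives of the intermediate points. For $\omega$-almost all $n$, the second coordinates along the chain lie in $[-m_n,m_n]$ and the steps have length at most $m_n$. By (\ref{bs1}), for $\omega$-almost all $n$,
\begin{equation}\label{bs3}
u_n\in2^{-2m_n}\ZZ\qquad\text{and}\qquad|u_n|\le Jm_n2^{2m_n}<2^{3m_n}.
\end{equation}
By (\ref{bs2}) with $m=3m_n$, the set $O$ lies within distance $24\e$ of $o$.

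Next, for $m=m_n$, consider the four paths $\{(u,k):-3m\le k\le3m\}$ in the Cayley graph of $\BS$, where
$$u=0,\qquad 2^{3m},\qquad 2^{3m}+2^{-3m},\qquad 2^{-3m}.$$
In this cyclic order, consecutive paths are joined by $a$-edges, alternately at $k=3m$ and at $k=-3m$. We obtain cycles of length $24m_n+4$ through $1$. Their limit is a loop $\gamma$ through $o$ of length at most $24\e$. By (\ref{bs3}), the last three sides of $\gamma$ miss $O$. Along the first side $\eta$ increases from $-3$ to $3$, and the part where $|\eta|<1$ lies in $O$. Hence $\lambda$ modulo $1$ has degree $1$ on $\gamma$.

It remains to extend this map to $X$ with small support. For $g\in G*\BS$, let $\rho(g)$ be the first syllable of $g$ if this syllable lies in $\BS$, and let $\rho(g)=1$ otherwise. By the normal form theorem, if $\rho(g)\ne\rho(h)$ then
$$\dist(g,h)=\dist(g,\rho(g))+\dist(\rho(g),\rho(h))+\dist(\rho(h),h).$$
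So $\rho$ induces a $1$-Lipschitz retraction $\rho\colon X\to Y$ which is locally constant on $X\setminus Y$. Define
$$f(x)=\lambda(\rho(x))\cdot\max\{0,\ 1-\dist(x,\rho(x))/\e\}\pmod 1 .$$
This map is continuous on the open set $X\setminus Y$, since $\rho$ is locally constant there. It is continuous at points of $Y$, since it differs from the continuous map $\lambda\circ\rho$ (modulo $1$) by at most $\dist(x,\rho(x))/\e$. Finally, $f$ vanishes outside the closed $25\e$-ball about $o$ and has degree $1$ on $\gamma$.
\end{proof}

Theorem \ref{thm-rigid} and Lemma \ref{lem-detect} together prove Theorem \ref{thm-B}.

\section{Proof of Theorem \ref{main}}

Let $\Gamma_0$ be the group from Theorem \ref{thm-A}, and let $\Lambda$ be a uniform lattice in $SL_3(\RR)$. The group
$$\Gamma=\Gamma_0*\Lambda*\BS$$
is finitely presented. We need the following facts from \cite{DS}.
\begin{enumerate}
\item[(i)] Since $\Gamma$ is hyperbolic relative to its three free factors, $\Con(\Gamma,d)$ is tree-graded with respect to the limits of their cosets, called \emph{pieces} \cite[Theorem 1.11]{DS}. Up to isometry the pieces are $\Con(\Gamma_0,d)$, $\Con(\Lambda,d)$ and $\Con(\BS,d)$.
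\item[(ii)] Distinct pieces share at most one point, and every path connected subset without cut points lies in a piece \cite[Section 2]{DS}.
\item[(iii)] Cones of $\BS$ have no cut points, since $\BS$ satisfies a law and is not virtually cyclic \cite[Section 6]{DS}. Neither do cones of $\Lambda$, since they are homeomorphic to Euclidean buildings of rank two (see \cite[Section 1]{DS}).
\end{enumerate}

Call a subset of a space a \emph{block} if it has more than one point and is maximal among the path connected subsets which remain path connected after removal of any point. Homeomorphisms map blocks to blocks. Two distinct blocks share at most one point, since otherwise their union would contradict maximality. By (ii), a piece without cut points is a block.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{thm-B}, applied to $G=\Gamma_0*\Lambda$, it suffices to count the cones of $\Gamma$ up to homeomorphism.

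(a) Fix $\omega$. For a nonempty set $S$ of primes, let $d^S$ be the sequence given by Theorem \ref{thm-A} for $A=\bigoplus_{p\in S}\ZZ/p\ZZ$. The spaces $\Con(\Gamma_0,d^S)$ are pairwise non-homeomorphic, and they have no cut points because $|A|>1$. By (i)--(iii), the blocks of $\Con(\Gamma,d^S)$ are exactly its pieces. They fall into at most three homeomorphism types, one of which is that of $\Con(\Gamma_0,d^S)$. Hence each homeomorphism type of $\Con(\Gamma,d^S)$ arises from at most three sets $S$. So there are $2^{\aleph_0}$ such types.

(b) Suppose that CH fails. Then $\Lambda$ has $2^{2^{\aleph_0}}$ pairwise non-homeomorphic cones \cite[Theorem 1.1]{KSTT}. Each of them is a block of the corresponding cone of $\Gamma$. A single cone of $\Gamma$ has at most $2^{\aleph_0}$ blocks, since a block is determined by any two of its points. Therefore $\Gamma$ has $2^{2^{\aleph_0}}$ pairwise non-homeomorphic cones.
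\end{proof}

\begin{rem}\label{rem-bound}
In \cite{KSTT} the scaling sequence is fixed to be $(n)$. This convention affects neither bound. Our sequences $d^S$ are strictly increasing sequences of integers. So $\Con(\Gamma,d^S)$ is the cone with scaling sequence $(n)$ with respect to the image of $\omega$ under $n\mapsto d^S_n$.

Conversely, the model-theoretic upper bound under CH holds for any $d$. For an infinite group $G$, the cone $\Con(G,d)$ is determined by the ultraproduct of the structures on $G$ with the constant $1$ and the relations $\dist(g,h)\le rd_n$, $r\in\mathbb Q$. Under CH this ultraproduct is saturated of cardinality $\aleph_1$. It is thus determined by its first-order theory, and there are at most $2^{\aleph_0}$ theories.
\end{rem}

\begin{rem}
The word problem in $\Gamma$ is unsolvable. Otherwise, whenever $m_k>1$, we could compute $w_k$ from $k$ as the first $w\in\mathcal W_k$ with $r_w\ne1$, which contradicts incompressibility for large $k$. We do not know whether there is a group as in Theorem \ref{main} with solvable word problem.
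\end{rem}

\end{document}
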